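\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}

\numberwithin{equation}{section}
\newcommand{\A}{{\mathcal A}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Pl}{{\mathcal P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
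\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[On local systems of small rank]
{On local systems of small rank on arrangement complements}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 32S22, 14F35; Secondary 52C35, 20F36, 55N25.}

\keywords{hyperplane arrangement, local system, monodromy group, characteristic variety, Sylvester--Gallai theorem}

\begin{abstract}
Let $\E$ be a local system of rank $r$, over any field, on the complement $M$ of a central complex hyperplane arrangement. We show that the hyperplanes whose local monodromy is not central in the monodromy group of $\E$ meet in codimension at most $9(r-1)$, see Theorem 4.4. The constant $9$ cannot be lowered below $4$. It follows that every irreducible local system of rank $r$ is, up to a rank one twist, the pull-back of a local system on an arrangement complement of dimension at most $9(r-1)$ under a linear projection, see Corollary 4.6. There is a version for homomorphisms to arbitrary groups, see Theorem 4.2. We also show that the whole first characteristic variety $\V_1(M)$, in any characteristic and including its translated components and isolated points, comes from the flats of codimension at most $5$, see Corollary 5.3.
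\end{abstract}

\maketitle

\section{Introduction} \label{s0}

Let $\A$ be a finite set of linear hyperplanes in $\C^{\ell}$, and let $M$ be its complement. Each flat $X$ of $\A$ gives a smaller arrangement $\A_X$, formed by the hyperplanes containing $X$, and an inclusion $p_X:M\to M_X$ of complements. Up to homotopy, $p_X$ is the linear projection to an arrangement complement of dimension $\rank X=\operatorname{codim}X$. This paper is about the question of which local systems on $M$, and which twisted cohomology classes, are pulled back from flats of small rank.

An answer is known for the positive dimensional components of the first characteristic variety $\V_1(M)$, the set of complex rank one local systems $\LL$ with $H^1(M,\LL)\neq 0$. These components come from maps to curves, by Arapura \cite{A}. Those through the origin correspond to multinets \cite{FY}. The translated ones, first found by Suciu \cite{S}, lie in non-translated components once some hypersurfaces are removed from $M$, by Dimca \cite{D}. Using the associated pencils, Pereira and Yuzvinsky \cite{PY} proved that the components of dimension at least two come from flats of rank at most $5$, and they obtained a weaker bound for the components of dimension one. This method needs a pencil, so it does not cover the isolated points of $\V_1(M)$.

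For local systems of higher rank there are factorization theorems on general varieties, see \cite{Z} and \cite{CS}. They concern non-rigid local systems with Zariski dense monodromy, and the maps they produce need not be linear. There are also results on special groups, such as Formanek's classification of the braid group representations of low degree \cite{F}.

We prove a statement which holds for all arrangements and all local systems. Let $\rho:\pi_1(M)\to\GL_r(\kk)$ be a representation over a field $\kk$. Call a hyperplane \emph{non-central} if its meridians are not sent to the center of the image of $\rho$, and let $d(\rho)$ be the codimension of the intersection of the non-central hyperplanes. Our main result, Theorem \ref{t2}, is the inequality
\begin{equation} \label{e0}
d(\rho)\le 9(r-1).
\end{equation}
The bound depends neither on $\ell$ nor on the number of hyperplanes, and $\rho$ may be rigid, reducible, or of finite image. Its order of growth is optimal, since $d(\rho)=4(r-1)$ occurs for every $r$, see Example \ref{ex1}.

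As a consequence, over an algebraically closed field every irreducible local system $\E$ of rank $r$ on $M$ has the form
$$\E\simeq\LL\otimes p_X^*\E_X, \qquad \rank\LL=1,\quad \rank X\le 9(r-1),$$
see Corollary \ref{c2}. Thus the classification of the irreducible local systems of a given rank, on all arrangement complements, is a problem in bounded dimension. Corollaries \ref{c3} and \ref{c4} give similar statements for the classes in $H^1(M,\E)$ and for branched coverings.

For cohomology with rank one coefficients we get a better constant. Over any field one has
\begin{equation} \label{e00}
\V_1(M,\kk)=\bigcup_{\rank X\le 5}p_X^*\,\V_1(M_X,\kk),
\end{equation}
see Corollary \ref{c5}. So the bound of Pereira and Yuzvinsky holds for all the components of the characteristic variety. We do not determine the best constants: the one in \eqref{e0} lies between $4$ and $9$, and the one in \eqref{e00} is $4$ or $5$. Nor do we decide whether $\V_1(M)$ is determined by the intersection lattice.

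The inequality \eqref{e0} is proved by restricting $\rho$ to a well chosen non-central hyperplane $H$. This replaces the monodromy group by a subgroup of a proper centralizer, and the point is to choose $H$ so that $d(\rho)$ drops by at most $9$. Section \ref{s1} reduces this to a question on points, lines and planes, which is answered in Section \ref{s2}. The tool used there, putting a configuration in isotropic position and comparing traces, goes back to Forster \cite{Fo} and to the quantitative Sylvester--Gallai theorems of \cite{BDWY} and \cite{DSW}. It is closely related to the inequality of de Borbon and Panov \cite{BP}. The number of successive restrictions is bounded by an argument of Kionke and Schesler \cite{KS}. The proof of \eqref{e00} also uses Nori's weak Lefschetz theorem \cite{N}, through a topological version of a recent vanishing criterion of Xie, Yu and Zheng \cite{XYZ}.

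\section{Central and non-central hyperplanes} \label{s1}

A \emph{flat} of $\A$ is an intersection of hyperplanes of $\A$, and its \emph{rank} is its codimension. We use the following standard facts. The meridians of a hyperplane form a conjugacy class in $\pi_1(M)$. The meridians of all the hyperplanes generate $\pi_1(M)$ and give a basis of $H_1(M,\Z)$. Deleting some hyperplanes from $\A$ induces a surjection of fundamental groups, whose kernel is generated by the meridians of the deleted hyperplanes. Affine and projective arrangements are covered by passing to the cone, which multiplies the complement by $\C^*$.

\begin{definition} \label{d1}
Let $\rho:\pi_1(M)\to G$ be a homomorphism to any group, with image $\Gamma$. We denote by $\NN(\rho)$ the set of hyperplanes $H\in\A$ whose meridians are not sent to the center of $\Gamma$. We set
$$d(\rho)=\rank\bigcap_{H\in\NN(\rho)}H.$$
\end{definition}

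Thus $d(\rho)=0$ if and only if $\Gamma$ is abelian.

Let $X$ be a flat and let $U$ be a small ball around a generic point of $X$. The inclusion $U\cap M\to M_X$ is a homotopy equivalence. Hence the inclusion $U\cap M\to M$ gives a \emph{local homomorphism}
$$\rho_X:\pi_1(M_X)\to G,$$
well defined up to conjugation. If $Y\supset X$ is another flat, then $(\rho_X)_Y=\rho_Y$ up to conjugation, as one sees by taking the generic point of $Y$ inside $U$. For $K\in\A$ we put
$$R(K)=\{L\subset K \mid L \text{ is a flat of rank two and } K\in\NN(\rho_L)\}.$$

\begin{lem} \label{l1}
(i) For every flat $X$ one has $\NN(\rho_X)\subset\NN(\rho)$.

\noindent (ii) If a flat $L$ of rank two lies on at most two hyperplanes of $\NN(\rho)$, then $\rho_L$ has abelian image. In particular, every $L\in R(K)$ lies on at least three hyperplanes of $\NN(\rho)$.
\end{lem}

\proof
The image of $\rho_X$ is a subgroup of $\Gamma$, and local meridians are meridians. This gives (i). The group $\pi_1(M_L)$ is generated by meridians $\gamma_1,\dots,\gamma_k$, one for each hyperplane containing $L$, whose product is central. Suppose that all of them, except possibly $\gamma_i$ and $\gamma_j$ with $i<j$, have central image in $\Gamma$. Then $\rho_L(\gamma_i\gamma_j)$ is central in the image of $\rho_L$. So $\rho_L(\gamma_i)$ and $\rho_L(\gamma_j)$ commute, and (ii) follows.
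\endproof

The next lemma is a variant of the classical argument of Zariski for lines carrying only nodes, compare \cite{CDP}.

\begin{lem} \label{l2}
Let $N$ be the complement of an affine line arrangement in $\C^2$, with coordinates $(s,t)$. Let $\{s=c\}$, $c\in\Sigma$, be its vertical lines, and assume that $K=\{s=0\}$ is one of them. Let $\Phi$ be the kernel of $s_*:\pi_1(N)\to\pi_1(\C\setminus\Sigma)$. Let $\sigma:\pi_1(N)\to G$ be a homomorphism such that, at each multiple point on $K$, the image of a local meridian of $K$ is central in the image of the local fundamental group. Then $\sigma(\gamma)$ commutes with $\sigma(\Phi)$ for every meridian $\gamma$ of $K$.
\end{lem}

\proof
Let $F$ be a generic fiber of $s:N\to\C\setminus\Sigma$. The image of $\pi_1(F)$ is normal in $\pi_1(N)$, since $s$ is a locally trivial fibration on a Zariski open subset of $N$. This image lies in $\Phi$ and contains a meridian of each non-vertical line. Hence it is equal to $\Phi$.

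Choose disjoint discs $\Delta_1,\dots,\Delta_m$ in the $t$-line around the multiple points of $K$. Choose $\epsilon>0$ so small that $K$ is the only vertical line in the tube $\{|s|<\epsilon\}$, and that each non-vertical line meets this tube over the interior of a single $\Delta_i$. Then $T=N\cap\{|s|<\epsilon\}$ is the union of the product
$$T_0=\{0<|s|<\epsilon\}\times\Big(\C\setminus\bigcup_i\operatorname{int}\Delta_i\Big)$$
and of the pieces $T_i=T\cap\{t\in\Delta_i\}$. The group $\pi_1(T_i)$ is the local fundamental group at the $i$-th point, and $T_i\cap T_0$ is connected. So $\pi_1(T)$ is generated by $\pi_1(T_0)$ and by the groups $\pi_1(T_i)$, attached along paths in $T_0$.

The loop $\gamma$ around $s=0$ is central in $\pi_1(T_0)$, and it slides along each attaching path to a local meridian of $K$ in $T_i$. By the hypothesis, $\sigma(\gamma)$ commutes with the image of $\pi_1(T)$. We may take $F\subset T$, so $\sigma(\gamma)$ commutes with $\sigma(\Phi)$. The same holds for the conjugates of $\gamma$, because $\Phi$ is normal.
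\endproof

\begin{cor} \label{c1}
If $K\in\NN(\rho)$, then $R(K)\neq\emptyset$.
\end{cor}

\proof
The image of $\rho$ is not abelian, so $\ell\ge2$. Let $N$ be the section of $M$ by a generic affine plane. By Zariski's theorem, $\pi_1(N)\to\pi_1(M)$ is onto. No two lines of the section are parallel, and the local homomorphisms at its multiple points are the $\rho_L$ with $L$ of rank two. If $R(K)$ is empty, then Lemma \ref{l2} applies with $\Sigma=\{0\}$. Since $\pi_1(N)$ is generated by $\Phi$ and $\gamma$, the element $\rho(\gamma)$ is central, a contradiction.
\endproof

We now restrict $\rho$ to a hyperplane $H\in\A$. Let $\A^H$ be the arrangement in $H$ cut out by the other hyperplanes, and let $M^H\subset H$ be its complement. Fix an equation $\alpha_H$ of $H$ and a vector $v$ with $\alpha_H(v)=1$. For a small enough positive continuous function $\epsilon$ on $M^H$, we have a map
$$M^H\times S^1\to M,\qquad (x,\lambda)\mapsto x+\lambda\,\epsilon(x)\,v.$$
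Its homotopy class does not depend on $v$ or $\epsilon$. We call its restriction to $\lambda=1$ the \emph{push-off}. Composing with $\rho$, we get a homomorphism
$$\rho^H:\pi_1(M^H)\to G.$$
The factor $S^1$ gives a meridian $\gamma_H$ of $H$ such that
\begin{equation} \label{e1}
\rho(\gamma_H)\ \text{ commutes with the image of }\rho^H.
\end{equation}

The following result gives a condition under which a non-central hyperplane stays non-central after restriction.

\begin{prop} \label{p1}
Let $H,K\in\NN(\rho)$ be distinct, and assume that no third hyperplane of $\NN(\rho)$ contains $H\cap K$. Assume also that some flat $X\subset H\cap K$ of rank three is contained in exactly one $L\in R(K)$. Then $H\cap K\in\NN(\rho^H)$.
\end{prop}

\proof
By Lemma \ref{l1}, the image of $\rho_{H\cap K}$ is abelian. Hence $L\neq H\cap K$, that is, $L\not\subset H$.

We work in a small ball around a generic point of $X$. Let $\delta$ be a meridian of $H\cap K$ in $M^H$, chosen inside this ball. Up to a connecting path, its push-off is a loop near a generic point of $H\cap K$. This loop has linking number $0$ with $H$, and linking number $1$ with each of the other hyperplanes containing $H\cap K$. As $\rho_{H\cap K}$ factors through homology, we get
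$$\rho^H(\delta)=\rho(\gamma)\,z,$$
where $\gamma$ is a meridian of $K$ in the ball and $z$ is central in $\Gamma$.

Suppose that $H\cap K\notin\NN(\rho^H)$. Then $\rho(\gamma)$ commutes with the image of $\rho^H$. In particular, $\rho_X(\gamma)$ commutes with the image of $(\rho_X)^H$. We show that $\rho_X(\gamma)$ is then central in the image of $\rho_X$. This contradicts $K\in\NN(\rho_L)\subset\NN(\rho_X)$.

Regard $\A_X$ as an arrangement in $\C^{\ell}/X=\C^3$. Choose coordinates $(s,t,u)$ such that $K=\{s=0\}$, $H=\{t=0\}$, and $\{u=0\}$ is another hyperplane of $\A$ containing $L$. The complement is $\C^*\times N$, where $N$ is its section by the plane $u=1$, and the factor $\C^*$ is central in the fundamental group. In this plane $L$ is the point at infinity of the vertical lines. The multiple points on $K$ correspond to the other flats of rank two between $X$ and $K$, and none of these is in $R(K)$. By Lemma \ref{l2}, $\rho_X(\gamma)$ commutes with $\rho_X(\Phi)$.

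The push-off of the punctured line $\{t=0,\ u=1\}$ in the $t$-direction is mapped by $s$ homeomorphically onto the complement of a finite set in $\C\setminus\Sigma$. So its fundamental group surjects onto $\pi_1(\C\setminus\Sigma)$, and together with $\Phi$ it generates $\pi_1(N)$. Since $\rho_X(\gamma)$ commutes with the images of both groups, it is central.
\endproof

\section{Weighted configurations and rich lines} \label{s2}

In this section $W$ is a complex vector space of dimension $n\ge1$, and $S$ is a finite set of one-dimensional subspaces which spans $W$. An \emph{$S$-subspace} is a subspace spanned by elements of $S$. The $S$-subspaces of dimension $1$, $2$ and $3$ are called \emph{points}, \emph{lines} and \emph{planes}, and $a\in F$ means that the point $a$ is contained in $F$. A line is \emph{rich} if it contains at least three points, and \emph{ordinary} otherwise.

We use the following consequence of the Hilbert--Mumford criterion and the Kempf--Ness theorem, see \cite{MFK}, Chapters 4 and 8, and \cite{KN}. Consider $k$ one-dimensional subspaces of $\C^m$, repetitions allowed, such that each subspace $U$ contains at most $(k/m)\dim U$ of them. Then the closure of the $\SL_m(\C)$-orbit of this $k$-tuple contains a $k$-tuple whose orthogonal projections add up to $(k/m)I$. Our set $S$ need not satisfy this semistability condition, so we apply the statement to the pieces of its Harder--Narasimhan filtration.

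\begin{lem} \label{l3}
One can assign a weight $x_a>0$ to each point $a$, and a subspace $\widehat F\subset\C^n$ to each $S$-subspace $F$, so that $F\mapsto\widehat F$ preserves dimensions and inclusions and the following hold. Here $P_a$ is the orthogonal projection onto $\widehat a$.

\noindent (i) $\sum_a x_aP_a=I$.

\noindent (ii) If $x_a\neq x_b$, then $\widehat a$ and $\widehat b$ are orthogonal.

\noindent (iii) If $a$ lies in the span of $T\subset S$, then $x_a\le\max_{b\in T}x_b$.
\end{lem}

\proof
Among the nonzero subspaces $U\subset W$ which maximize the ratio $\#\{a\in S\mid a\subset U\}/\dim U$, let $W_1$ be one of largest dimension. Repeat this in $W/W_1$ with the images of the remaining points, counted with multiplicities, and so on. We get a filtration $0=W_0\subset W_1\subset\dots\subset W_q=W$. Let $S_j$ be the set of points in $W_j$ but not in $W_{j-1}$, and let $\mu_j=|S_j|/\dim(W_j/W_{j-1})$. By construction $\mu_1>\dots>\mu_q>0$, and each subspace $U$ of $W_j/W_{j-1}$ contains the images of at most $\mu_j\dim U$ points of $S_j$. Set $x_a=1/\mu_j$ for $a\in S_j$. Then (iii) holds.

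Identify $\gr W=\bigoplus_jW_j/W_{j-1}$ with $\C^n$, so that the summands are orthogonal. The map $F\mapsto\gr F$ preserves dimensions and inclusions. By the result recalled above, there is a sequence $g_i\in\prod_j\SL(W_j/W_{j-1})$ such that the subspaces $g_i(\gr a)$ converge, and the projections onto the limits, for $a\in S_j$, add up to $\mu_j$ times the projection onto the $j$-th summand. After passing to a subsequence, $g_i(\gr F)$ converges in a Grassmannian for each of the finitely many $S$-subspaces $F$. Let $\widehat F$ be the limit. Then (i) and (ii) hold.
\endproof

Fix such data, and put $u_{ab}=\tr(P_aP_b)\in[0,1]$. Taking the trace of the identity (i) and of its square gives
\begin{equation} \label{e2}
\sum_ax_a=n,\qquad \sum_{a,b}x_ax_bu_{ab}=n.
\end{equation}
All sums over pairs are over ordered pairs. For a rich line $L$, let $\nu_L$ be the number of its points and $\xi_L$ their largest weight. For $b\in L$ define
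$$m_L=\sum_{a,a'\in L,\ a\neq a'}x_ax_{a'}u_{aa'},\qquad
c(b,L)=\begin{cases}\xi_L/2&\text{if }x_b=\xi_L,\\ \xi_L&\text{if }x_b<\xi_L.\end{cases}$$

\begin{lem} \label{l4}
One has $\sum_Lm_L<n$, the sum being over the rich lines. Moreover, each rich line $L$ satisfies
\begin{gather}
m_L\ge\tfrac12\,\nu_L(\nu_L-2)\,\xi_L^2, \label{e3}\\
\sum_{a,b\in L,\ a\neq b}x_ax_b(1-u_{ab})\le3m_L, \label{e4}\\
\sum_{b\in L}x_b\,c(b,L)\le m_L. \label{e5}
\end{gather}
\end{lem}

\proof
The first claim follows from \eqref{e2}, because two distinct points lie on a single line and the diagonal terms are positive.

Write $\nu=\nu_L$ and $\xi=\xi_L$. By Lemma \ref{l3} (iii), at most one point of $L$ has weight less than $\xi$.

Suppose that there is no such point. The Hermitian operator $\sum_{a\in L}P_a$ has trace $\nu$ and rank at most $2$, so its square has trace at least $\nu^2/2$. Hence $m_L\ge(\nu^2/2-\nu)\xi^2$, which is \eqref{e3}. The left side of \eqref{e5} is $\nu\xi^2/2$, and this is at most $m_L$.

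Suppose that there is one such point $a$. For each of the other points $b\in L$, the subspace $\widehat b$ is the orthogonal complement of $\widehat a$ in $\widehat L$. Hence $m_L=(\nu-1)(\nu-2)\xi^2$, which implies \eqref{e3}. The left side of \eqref{e5} is at most $(\nu+1)\xi^2/2$, and this is at most $m_L$ because $\nu\ge3$.

In both cases the left side of \eqref{e4} is at most $\nu(\nu-1)\xi^2-m_L$. Since $\nu-1\le2(\nu-2)$, the inequality \eqref{e4} follows from \eqref{e3}.
\endproof

Now suppose that for each point $b$ we are given a \emph{non-empty} set $R(b)$ of rich lines through $b$.

\begin{definition} \label{d2}
A point $a$ \emph{sees} a point $b\neq a$ if the line through $a$ and $b$ is ordinary, and some plane through $a$ and $b$ contains exactly one line of $R(b)$.
\end{definition}

Let $C(b)$ be the set of points $a\ne b$ which span an ordinary line with $b$ but do not see $b$. The next lemma says that this set has small weight. Put
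$$Y_b=\sum_{a\in C(b)}x_a(1-u_{ab}),\qquad w_b=\sum_{L\in R(b)}c(b,L).$$

\begin{lem} \label{l5}
For every point $b$ one has $Y_b\le4+2w_b$.
\end{lem}

\proof
Let $k=|R(b)|\ge1$, and let $\Pl$ be the set of planes spanned by two lines of $R(b)$. Let $k_\Pi\ge2$ be the number of lines of $R(b)$ in $\Pi\in\Pl$. Then
\begin{equation} \label{e6}
\sum_{\Pi\in\Pl}k_\Pi^2\le2\sum_{\Pi\in\Pl}k_\Pi(k_\Pi-1)=2k(k-1)\le2k^2.
\end{equation}
If $a\in C(b)$ and $L\in R(b)$, then $a\notin L$ because $L$ is rich. The plane spanned by $a$ and $L$ belongs to $\Pl$, because $a$ does not see $b$. So, for each $L\in R(b)$, the planes of $\Pl$ containing $L$ partition $C(b)$.

For $a\in C(b)$, let $t_a$ be the number of planes of $\Pl$ through $a$. We claim that
\begin{equation} \label{e7}
t_ax_a\le w_b.
\end{equation}
No two of these planes share a line of $R(b)$. It is therefore enough to show that $c(b,L)+c(b,L')\ge x_a$ when $L,L'\in R(b)$ span a plane through $a$. If $x_a\le x_b$, each term is at least $x_b/2\ge x_a/2$. If $x_a>x_b$, then by Lemma \ref{l3} (iii) one of the two lines, say $L$, has $\xi_L\ge x_a>x_b$. Then $c(b,L)=\xi_L\ge x_a$. This proves \eqref{e7}.

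Let $Q=I-P_b$ and consider the positive semidefinite operators
$$A_a=x_aQP_aQ,\qquad A=\sum_{a\in C(b)}A_a,\qquad A_\Pi=\sum_{a\in C(b),\ a\in\Pi}A_a.$$
The operator $A_a$ has rank at most one and trace $y_a=x_a(1-u_{ab})\le x_a$. By Lemma \ref{l3} (i) we have $A\le I$, and so $\tr A^2\le\tr A=Y_b$. Two distinct points of $C(b)$ are not collinear with $b$, so they lie together in at most one plane of $\Pl$. Write $\|A_\Pi\|^2=\tr A_\Pi^2$. Using $\tr(A_aA_{a'})\ge0$ and \eqref{e7}, we obtain
\begin{equation} \label{e8}
\sum_{\Pi\in\Pl}\|A_\Pi\|^2\le\tr A^2+\sum_{a\in C(b)}t_ay_a^2\le(1+w_b)Y_b.
\end{equation}

Fix $L\in R(b)$, and let $e$ be a unit vector of $\widehat L$ orthogonal to $\widehat b$. If $\Pi\in\Pl$ contains $L$, let $f$ be a unit vector of $\widehat\Pi$ orthogonal to $\widehat L$. The image of $A_\Pi$ lies in the span of $e$ and $f$, and therefore
$$\tr A_\Pi-\langle A_\Pi e,e\rangle=\langle A_\Pi f,f\rangle\le\|A_\Pi\|.$$
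Summing over the planes of $\Pl$ which contain $L$ gives
$$Y_b-1\le\tr A-\langle Ae,e\rangle\le\sum_{\Pi\supset L}\|A_\Pi\|.$$
Now sum over $L\in R(b)$ and apply the Cauchy--Schwarz inequality, together with \eqref{e6} and \eqref{e8}:
$$k(Y_b-1)\le\sum_{\Pi\in\Pl}k_\Pi\|A_\Pi\|\le k\sqrt{2(1+w_b)Y_b}.$$
We may assume that $Y_b\ge1$. Then $Y_b^2-2Y_b\le2(1+w_b)Y_b$, which is the claim.
\endproof

\begin{prop} \label{p2}
For a point $a$, let $F_a$ be the span of $a$ and of all the points seen by $a$. Then $\dim F_a\ge n-8$ for some $a$.
\end{prop}

\proof
Let $Q_a$ be the orthogonal projection onto the orthogonal complement of $\widehat{F_a}$. Then $Q_a\le I-P_a$, and $Q_aP_b=0$ for $b\in F_a$. Hence
$$n-\dim F_a=\tr Q_a=\sum_bx_b\tr(Q_aP_b)\le\sum_{b\notin F_a}x_b(1-u_{ab}).$$
If $b\notin F_a$, then either $a$ and $b$ span a rich line, or $a\in C(b)$. Put $m=\sum_Lm_L<n$, the sum being over the rich lines. By \eqref{e5} we have $\sum_bx_bw_b\le m$. Multiply the inequality above by $x_a$ and sum over $a$. By \eqref{e4} and Lemma \ref{l5},
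$$\sum_ax_a(n-\dim F_a)\le3m+\sum_bx_bY_b\le3m+4n+2m<9n.$$
As $\sum_ax_a=n$, one of the integers $n-\dim F_a$ is less than $9$.
\endproof

\section{Non-central hyperplanes and local systems of rank $r$} \label{s3}

We return to a homomorphism $\rho:\pi_1(M)\to G$ with image $\Gamma$, and combine the two previous sections.

\begin{prop} \label{p3}
If $d(\rho)>0$, there is a hyperplane $H\in\NN(\rho)$ such that $d(\rho^H)\ge d(\rho)-9$.
\end{prop}

\proof
Let $W\subset(\C^{\ell})^*$ be spanned by the equations $\alpha_K$ of the hyperplanes $K\in\NN(\rho)$, and let $S$ be the set of the subspaces $\C\alpha_K$. Then $n=\dim W=d(\rho)$, and an $S$-subspace of dimension $i$ is the annihilator of a flat of rank $i$. By Lemma \ref{l1} and Corollary \ref{c1}, each $R(K)$ becomes a non-empty set of rich lines through the point $\C\alpha_K$.

If $\C\alpha_H$ sees $\C\alpha_K$, the hypotheses of Proposition \ref{p1} hold, and so $H\cap K\in\NN(\rho^H)$. Choose $H$ by Proposition \ref{p2}. The equations of the hyperplanes seen by $H$ span, together with $\alpha_H$, a space of dimension at least $n-8$. Their restrictions to $H$ thus span a space of dimension at least $n-9$.
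\endproof

\begin{thm} \label{t1}
Let $\rho:\pi_1(M)\to G$ be a homomorphism to any group, with image $\Gamma$. Then there are an integer $m\ge d(\rho)/9$ and elements $g_1,\dots,g_m,h_1,\dots,h_m$ of $\Gamma$ such that
\begin{equation} \label{e9}
g_ih_i\neq h_ig_i\ \text{ for all } i,\qquad g_ig_j=g_jg_i\ \text{ and }\ g_ih_j=h_jg_i\ \text{ for } i<j.
\end{equation}
In particular, the centralizers in $\Gamma$ of the sets $\{g_1,\dots,g_i\}$, $0\le i\le m$, form a strictly decreasing chain.
\end{thm}

\proof
We use induction on $\ell$. If $d(\rho)=0$, take $m=0$. Otherwise choose $H$ as in Proposition \ref{p3}, and put $g_1=\rho(\gamma_H)$ with $\gamma_H$ as in \eqref{e1}. Since $H\in\NN(\rho)$, some $h_1\in\Gamma$ does not commute with $g_1$. The induction hypothesis, applied to $\rho^H$, gives elements $g_2,\dots,g_m,h_2,\dots,h_m$ in the image of $\rho^H$, with $m-1\ge(d(\rho)-9)/9$. They commute with $g_1$ by \eqref{e1}.
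\endproof

The proof of the next lemma is that of Kionke and Schesler \cite{KS}, who treat pairs $(g_i,h_i)$ commuting with one another. The weaker relations \eqref{e9} are enough for their argument.

\begin{lem} \label{l6}
Let $\kk$ be a field. If $g_1,\dots,g_m,h_1,\dots,h_m\in\GL_r(\kk)$ satisfy \eqref{e9}, then $m\le r-1$.
\end{lem}

\proof
We may assume that $\kk$ is infinite. Then there are a vector $v$ and a linear form $\lambda$ such that $\lambda(v)\neq0$ and $\lambda((g_ih_i-h_ig_i)v)\neq0$ for all $i$. Consider the alternating form $\omega(g,h)=\lambda((gh-hg)v)$ on the space of $r\times r$ matrices. The matrix $(\omega(g_i,g_j))$ is zero, and the matrix $(\omega(g_i,h_j))$ is triangular with nonzero diagonal. Hence $\omega$ has rank at least $2m$. On the other hand, its radical contains all the matrices preserving both $\kk v$ and $\ker\lambda$. These form a subspace of codimension $2(r-1)$.
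\endproof

Theorem \ref{t1} and Lemma \ref{l6} together prove the main theorem of the paper.

\begin{thm} \label{t2}
Let $M$ be the complement of a central complex hyperplane arrangement, let $\kk$ be a field, and let $\rho:\pi_1(M)\to\GL_r(\kk)$ be a representation. Then
$$d(\rho)\le9(r-1).$$
That is, there is a flat $X$ of rank at most $9(r-1)$ such that the monodromy around every hyperplane not containing $X$ is central in the image of $\rho$.
\end{thm}

\begin{ex} \label{ex1}
Let $M$ be the complement of the twelve hyperplanes $z_i=\pm z_j$ in $\C^4$. They carry a well known net, see \cite{PY}, given by the map
$$f=\frac{(z_1^2-z_2^2)(z_3^2-z_4^2)}{(z_1^2-z_3^2)(z_2^2-z_4^2)}:M\to\C\setminus\{0,1\}.$$
The homomorphism $f_*$ sends each meridian to a loop around $0$, $1$ or $\infty$. It is onto, as one sees already near the flat $z_1=z_2=z_3$. Map the loops around $0$ and $1$ to the affine maps $w\mapsto2w$ and $w\mapsto2w+1$. The group they generate has trivial center, and the loop around $\infty$ has non-trivial image. We obtain $\rho:\pi_1(M)\to\Aff(\C)\subset\GL_2(\C)$ for which all twelve hyperplanes are non-central, so $d(\rho)=4$.

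The group $\Aff(\C)^{r-1}$ embeds in $\Aff(\C^{r-1})\subset\GL_r(\C)$. Hence the product of $r-1$ copies of this example has rank $r$ and $d(\rho)=4(r-1)$.

Linear growth occurs for irreducible representations as well. The reduced Gassner representation of the pure braid group on $r+1\ge3$ strands is irreducible of rank $r$ for generic parameters. All its meridians act by complex reflections, so $d(\rho)=r$.
\end{ex}

\begin{cor} \label{c2}
Let $\E$ be an irreducible local system of rank $r$ on $M$, over an algebraically closed field. Then there are a flat $X$ of rank at most $9(r-1)$, an irreducible local system $\E_X$ on $M_X$, and a rank one local system $\LL$ on $M$ such that $\E\simeq\LL\otimes p_X^*\E_X$.
\end{cor}

\proof
Let $\rho$ be the monodromy of $\E$, and take $X$ as in Theorem \ref{t2}. By Schur's lemma, the meridians of the hyperplanes not containing $X$ act by scalars. Since the meridians give a basis of $H_1(M,\Z)$, some character $\chi$ of $\pi_1(M)$ takes these same values on them. Then $\chi^{-1}\otimes\rho$ factors through $\pi_1(M_X)$.
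\endproof

When $\E$ has non-zero first cohomology, no twist is needed.

\begin{cor} \label{c3}
Let $\E$ be a non-trivial irreducible local system of rank $r$ on $M$, over any field $\kk$, and let $0\neq\eta\in H^1(M,\E)$. Then both $\E$ and $\eta$ are pulled back from $M_X$, for some flat $X$ of rank at most $9r$.
\end{cor}

\proof
A cocycle representing $\eta$ defines a representation $\rho:\pi_1(M)\to\Aff(\kk^r)\subset\GL_{r+1}(\kk)$. Its linear part is the monodromy of $\E$, and its image $\Gamma$ has no fixed point in $\kk^r$.

We claim that $\Gamma$ has trivial center. Let $w\mapsto Cw+c$ be a central element. By Schur's lemma, $C-I$ is invertible or zero. In the first case the element has a unique fixed point, which is then fixed by $\Gamma$; this is excluded. In the second case $c$ is an invariant vector of $\E$, so $c=0$.

It follows that the meridians of the hyperplanes outside $\NN(\rho)$ have trivial image. Hence $\rho$ factors through $\pi_1(M_X)$ for the flat $X$ given by Theorem \ref{t2}.
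\endproof

\begin{cor} \label{c4}
Consider a covering of $M$ of degree $e\ge3$ whose monodromy group has trivial center, for instance the symmetric group. Then it is pulled back from $M_X$, for some flat $X$ of rank at most $9(e-2)$.
\end{cor}

\proof
The monodromy group acts faithfully on the vectors of $\Q^e$ with coordinate sum zero. Apply Theorem \ref{t2} with $r=e-1$.
\endproof

\begin{rk} \label{r1}
These results are special to hyperplanes. Let $q_1,q_2$ be generic quadratic forms in any number of variables, and let $U$ be the complement of the three quadrics $q_1q_2(q_1-q_2)=0$. Pulling back by $q_1/q_2:U\to\C\setminus\{0,1\}$ gives irreducible local systems of rank two with non-scalar monodromy around all three quadrics. No twist of them comes from a smaller space by a linear projection.
\end{rk}

\section{Non-central hyperplanes and the characteristic variety} \label{s4}

For $r=1$ the bound in Corollary \ref{c3} can be lowered from $9$ to $5$. Let $\LL$ be a non-trivial rank one local system over a field $\kk$, and let $0\neq\eta\in H^1(M,\LL)$. Let $\rho:\pi_1(M)\to\Aff(\kk)$ be the associated representation. We saw that its image has trivial center. So $\NN(\rho)$ is the set of hyperplanes whose meridians have non-trivial image. We may therefore replace $\A$ by $\NN(\rho)$, and assume that $\ell=d(\rho)$. We call this number $n$, and we assume that $n\ge3$.

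Write $\A=B\sqcup D$, where $B\neq\emptyset$ is the set of hyperplanes around which $\LL$ has non-trivial monodromy. The meridians of the hyperplanes in $D$ act by non-zero translations. Call a flat $L$ of rank two \emph{special} if $\rho_L$ has non-abelian image.

An element of $\Aff(\kk)$ with linear part different from $1$ has a unique fixed point. Its centralizer is the stabilizer of that point, which is abelian and contains no non-zero translation. This has two consequences.

\medskip

(A) A flat of rank two lying on a hyperplane of $B$ and on a hyperplane of $D$ is special.

\medskip

(B) A special flat lies on at least three hyperplanes, and at least two of them are in $B$.

\medskip

Indeed, the first part of (B) is Lemma \ref{l1}. If no hyperplane of $B$ contains $L$, then the image of $\rho_L$ consists of translations. If exactly one does, then the central product of the local meridians has linear part different from $1$. In both cases the image is abelian.

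Give the hyperplanes the weights $x_H$ of Lemma \ref{l3}, applied to their equations. Let $\beta$ and $\delta$ be the total weights of $B$ and $D$, so that $\beta+\delta=n$. Let $\beta_L$ and $\delta_L$ be the total weights of the hyperplanes of $B$ and of $D$ containing $L$. From now on, sums over $L$ are over the special flats.

The next inequality was obtained by Xie, Yu and Zheng \cite{XYZ}, by Hodge theory, for the complex local systems attached to the Milnor fiber of a line arrangement. We derive it from the following case of Nori's weak Lefschetz theorem \cite{N}. Let $E$ be an effective divisor with connected support on a smooth projective surface $Z$, such that $E\cdot C>0$ for every component $C$ of $E$. Then, for every curve $R\subset Z$ and every connected open neighborhood $T$ of the support of $E$, the map $\pi_1(T\setminus R)\to\pi_1(Z\setminus R)$ is onto.

\begin{lem} \label{l7}
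One has $\sum_L\beta_L^2\ge\beta^2$.
\end{lem}

\proof
The orbits of $\C^*$ in $M$ give a central element of $\pi_1(M)$, so $\rho$ descends to the projectivized complement. Cut by a generic projective plane. The fundamental group of the section surjects onto that of the projectivized complement, and the multiple points of the section correspond to the flats of rank two. Let $Z$ be the blow-up of the plane at the points corresponding to special flats. Let $R\subset Z$ be the total transform of the arrangement, and let $C_H$ be the strict transform of the line cut out by $H$. Then
$$\Big(\sum_{H\in B}x_HC_H\Big)^2=\beta^2-\sum_L\beta_L^2.$$

Suppose that this number is positive. Then the intersection matrix of some connected component of $\bigcup_{H\in B}C_H$ has a positive eigenvalue. Its off-diagonal entries are non-negative. By the Perron--Frobenius theorem, its largest eigenvalue has an eigenvector with positive entries. Approximating this vector by a rational one and clearing denominators, we get a divisor $E$ as in Nori's theorem, supported on that component.

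At each point of the support of $E$, the local monodromy group of $\rho$ is abelian. Indeed, either $R$ has normal crossings there, or the point corresponds to a non-special flat. This group contains an element with linear part different from $1$, so it has exactly one fixed point in $\kk$. Thus the flat bundle of affine lines on $Z\setminus R$ defined by $\rho$ has a unique germ of flat section at each point of the support of $E$. By uniqueness, these germs glue to a flat section over $T\setminus R$, for some connected neighborhood $T$ of this support. By Nori's theorem the whole image of $\rho$ has a fixed point. This contradicts $\eta\neq0$.
\endproof

\begin{thm} \label{t3}
Let $M$ be the complement of a central complex hyperplane arrangement. Let $\LL$ be a non-trivial rank one local system on $M$ over any field, and let $0\neq\eta\in H^1(M,\LL)$. Then both $\LL$ and $\eta$ are pulled back from $M_X$, for some flat $X$ of rank at most $5$.
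\end{thm}

\proof
In the notation above, we have to show that $n\le5$, and we may assume that $n\ge3$. By (A) we have
\begin{equation} \label{e10}
\sum_L\beta_L\delta_L=\beta\delta.
\end{equation}
By (B), each special flat $L$ gives a rich line, with $\beta_L+\delta_L\le\nu_L\xi_L$ and $\delta_L\le(\nu_L-2)\xi_L$. Since $\nu_L-2\ge\nu_L/3$, Lemma \ref{l4} yields
\begin{equation} \label{e11}
n>\frac16\sum_L(\beta_L+\delta_L)^2\qquad\text{and}\qquad n>\frac12\sum_L\delta_L(\beta_L+\delta_L).
\end{equation}

Case 1. Assume that $\delta\le\beta$. Put $s=(\sum_L\beta_L^2)^{1/2}$, so that $s\ge\beta\ge\delta$ by Lemma \ref{l7}. The Cauchy--Schwarz inequality and \eqref{e10} give
$$\Big(\sum_L(\beta_L+\delta_L)^2\Big)^{1/2}\ge\frac{s^2+\beta\delta}{s}=\beta+\delta+\frac{(s-\beta)(s-\delta)}{s}\ge n.$$
The first inequality in \eqref{e11} now shows that $n<6$.

Case 2. Assume that $\delta>\beta$. Let $k_L\ge2$ be the number of hyperplanes of $B$ containing $L$. By (A) we have $\sum_Lk_L\delta_L=|B|\,\delta$, and as in \eqref{e6} we have $\sum_Lk_L^2\le2|B|^2$. So $\sum_L\delta_L^2\ge\delta^2/2$, by the Cauchy--Schwarz inequality. Since $\beta<n/2$, the second inequality in \eqref{e11} gives
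$$n>\frac{\beta\delta}{2}+\frac{\delta^2}{4}=\frac{n^2-\beta^2}{4}>\frac{3n^2}{16}.$$
Hence $n<16/3$.
\endproof

Write $\V_1(M,\kk)$ for the set of characters $\chi\in\Hom(\pi_1(M),\kk^*)$ such that $H^1(M,\kk_\chi)\neq0$.

\begin{cor} \label{c5}
For every non-empty central arrangement and every field $\kk$, one has
$$\V_1(M,\kk)=\bigcup_{\rank X\le5}p_X^*\,\V_1(M_X,\kk).$$
In particular, $H^1(M,\LL)=0$ whenever the hyperplanes around which the rank one local system $\LL$ has non-trivial monodromy meet in codimension at least $6$.
\end{cor}

\proof
The trivial character lies in both sides. The map $p_X$ is onto on fundamental groups, so $p_X^*$ is injective on twisted $H^1$. This gives one inclusion, and Theorem \ref{t3} gives the other.
\endproof

\begin{rk} \label{r2}
The representation $\rho$ in Example \ref{ex1} shows that flats of rank $4$ are needed in Corollary \ref{c5}. We know no example which needs a flat of rank $5$, and no representation of rank $r$ with $d(\rho)>4(r-1)$.
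\end{rk}

\end{document}
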